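\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\begin{abstract}
We prove global existence and scattering for small, compactly supported solutions to quasilinear Maxwell equations in biaxial crystals, provided that the quadratic nonlinearity satisfies the null condition. If the condition fails, no non-trivial small solution scatters. Conical refraction lowers the decay to $t^{-1/2}$ along four rays, which is far too slow for the usual energy method. We replace the energy by the wave action and exploit the scaling vector field near these rays. The decay is recovered from an $L^p$ estimate for the Fourier transform of the radiated waves.
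\end{abstract}
\title[The null condition in crystal optics]{The null condition for Maxwell equations in media: the fully anisotropic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

In a medium without charges and currents, the electromagnetic field obeys
\begin{equation}\label{eq:Maxwell}
\left\{\begin{aligned}
\partial_t\cD&=\nabla\times\cH, & \nabla\cdot\cD&=0, \qquad (t,x)\in[0,\infty)\times\R^3,\\
\partial_t\cB&=-\nabla\times\cE, & \nabla\cdot\cB&=0.
\end{aligned}\right.
\end{equation}
We write $u=(\cD,\cB)$. If the medium is homogeneous and lossless and responds instantaneously, the material laws come from an energy density $h(u)$:
\[
\cE=\partial_{\cD}h(u),\qquad \cH=\partial_{\cB}h(u).
\]

\begin{assumption}\label{ass}
The function $h$ is smooth and uniformly convex on a closed ball around $0\in\R^6$, and
\[
h(u)=\tfrac12\big(\cD\cdot\varepsilon^{-1}\cD+\cB\cdot\mu^{-1}\cB\big)+h_3(u)+O(|u|^4).
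\]
Here $h_3$ is a cubic form, $\varepsilon$ and $\mu$ are symmetric and positive definite, and $\mu^{-1}\varepsilon$ has three distinct eigenvalues.
\end{assumption}

This is the fully anisotropic case, which describes biaxial crystals. Schippa and Schnaubelt \cite{SS} proved Strichartz estimates for rough media of this type. For small data and a class of diagonal nonlinear laws, they deduced local well-posedness in $H^s$, $s>\frac{43}{18}$. The present paper concerns the behaviour of small solutions for all times.

For wave equations in three dimensions, quadratic terms can destroy small solutions \cite{John}. Klainerman \cite{Kl} and Christodoulou \cite{Ch} showed that the null condition prevents this. Their theorem extends to rotationally invariant systems such as isotropic elasticity \cite{Si} and Born--Infeld electrodynamics \cite{Sp}. The corresponding problem for crystals goes back to John and Klainerman; see the accounts in \cite{An,Wa}.

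In a biaxial crystal there are no rotations or boosts, and the characteristic surface has conical points and curves of vanishing curvature. The uniform decay rate of linear waves is only $t^{-1/2}$, by Liess \cite{Li91}. From this rate Liess \cite{Li89} derived global existence for nonlinearities of high order. At this rate, however, cubic terms are already critical, and quadratic terms miss integrability by half a power of $t$. Later work treats model systems: Anderson \cite{An} studied cubic anisotropic wave systems in two dimensions, and Wang \cite{Wa} studied a semilinear quadratic model for uniaxial crystals. We know of no earlier global result for \eqref{eq:Maxwell} in a biaxial crystal with $h_3\neq0$.

A vector $r=(\cD,\cB)\neq0$ is called a \emph{polarization} if the linearized system has plane wave solutions $F(\sigma\cdot x-t)r$. This means that
\[
\cD=-\sigma\times\mu^{-1}\cB,\qquad \cB=\sigma\times\varepsilon^{-1}\cD\qquad\text{for some }\sigma\in\R^3 .
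\]
The \emph{null condition} requires that no plane wave interacts with itself to leading order:
\begin{equation}\label{eq:null}
h_3(r)=0\qquad\text{for every polarization } r.
\end{equation}
For arbitrary linear forms $l_1,l_2,l_3$, it is satisfied by
\[
h_3=l_1(u)\,\cD\cdot\mu^{-1}\cB+l_2(u)\,\cB\cdot\varepsilon^{-1}\cD+l_3(u)\,(\cD\cdot\varepsilon^{-1}\cD-\cB\cdot\mu^{-1}\cB).
\]
Nothing is required of the higher-order terms. In particular, \eqref{eq:null} holds trivially for the Kerr law $\cD=\varepsilon\cE+|\cE|^2\cE$ and for the cubic examples in \cite{SS}.

We denote by $\bar v_1,\dots,\bar v_4$ the four singular points of the ray surface, see Lemma~\ref{lem:geometry}. A \emph{free wave} is a solution to the linearization of \eqref{eq:Maxwell} at $u=0$. Our main result is the Klainerman--Christodoulou theorem for crystal optics.

\begin{theorem}\label{thm:global}
Let Assumption \ref{ass} and \eqref{eq:null} hold, and let $s\in\mathbb N$. There are $N_0\in\mathbb N$ and $c,\epsilon_*>0$ with the following property. Suppose that $u_0$ is smooth, divergence-free, and supported in the unit ball, and that $\epsilon_0=\|u_0\|_{H^{N_0}}\le\epsilon_*$. Then \eqref{eq:Maxwell} has a unique global smooth solution with $u(0)=u_0$. It satisfies
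\begin{equation}\label{eq:decay}
\sum_{|\alpha|\le s}|\partial^\alpha u(t,x)|\lesssim\epsilon_0\sum_{i=1}^4\jb{t}^{-\frac12}\jb{x-t\bar v_i}^{-\frac12},
\end{equation}
and there is a free wave $u_+$ such that $\|u(t)-u_+(t)\|_{H^s}\lesssim\epsilon_0\jb{t}^{-c}$.
\end{theorem}

Thus the solution decays like $t^{-1}$ away from the four rays $x=t\bar v_i$, and at Liess' rate on them. Other compact supports are covered by scaling. Our second result shows that the null condition cannot be weakened.

\begin{theorem}\label{thm:necessary}
Let Assumption \ref{ass} hold, and suppose that \eqref{eq:null} fails. If a solution $u\in C([0,\infty);H^2)$ to \eqref{eq:Maxwell} satisfies $\|u(t)-u_+(t)\|_{H^2}\to0$ for a free wave $u_+$, then $u=0$.
\end{theorem}

Hence small localized waves in a biaxial crystal are global and scatter \emph{if and only if} \eqref{eq:null} holds. Theorem \ref{thm:necessary} makes no assertion about blow-up.

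The main difficulty in Theorem \ref{thm:global} is the energy estimate, because \eqref{eq:decay} and Gr\"onwall's lemma only give the bound $\exp(C\epsilon_0\sqrt t)$. Consider a wave at distance $\varrho$ from a singular ray whose group velocity differs from $\bar v_i$ by $\rho$. Under \eqref{eq:null} its frequency changes at the relative rate $\epsilon_0\rho(t\varrho)^{-1/2}$. This exceeds $\epsilon_0/t$ only if $t\rho^2\gg\varrho$, and in that region the scaling field $S=t\partial_t+x\cdot\nabla$ is elliptic. We can therefore trade a derivative for $S$, in the spirit of Klainerman--Sideris \cite{KS}.

No such trade is possible for the highest power of $S$. For this reason we estimate the wave action (cf.\ \cite{Wh}), an $\dot H^{-1/2}$ norm, which is insensitive to changes of frequency. We obtain polynomial growth with an exponent independent of the number of derivatives.

To prove decay, we decompose the solution according to the time at which its parts are radiated. We use space-time resonances \cite{GMS,PS} and bounds on the Fourier side, which are related to the norms in \cite{IP,Wa}. It suffices to gain an arbitrarily small power of time in $L^p_\xi$, $p$ large. Most degenerate interactions can then be discarded by semialgebraic arguments.

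\smallskip
\emph{Outline of the paper.} Section \ref{sec:linear} treats the Fresnel surface and linear decay. Section \ref{sec:reduction} reduces Theorem \ref{thm:global} to three estimates, which are proved in Sections \ref{sec:energy}, \ref{sec:radiation}, and \ref{sec:pointwise}. Theorem \ref{thm:necessary} is shown in Section \ref{sec:necessity}. We write $\hat f(\xi)$ for the spatial Fourier transform and $\tilde f(\zeta)$, $\zeta=(\tau,\xi)$, for the space-time Fourier transform. The symmetric trilinear form associated with $h_3$ is also denoted by $h_3$.

\section{The Fresnel surface and decay of free waves}\label{sec:linear}

\subsection{Duality between normals and rays}
The geometry in this subsection is classical \cite{BW,MS}. We derive it in the form needed later.

A linear change of $x$ preserves \eqref{eq:Maxwell} if $\cE,\cH$ are transformed as one-forms and $\cD,\cB$ as two-forms. In this way we arrange $\mu=1$. We equip $\R^6$ with the norm $|u|^2=\cD\cdot\varepsilon^{-1}\cD+\cB\cdot\cB$, to which all gradients and adjoints refer. With the abbreviations $\cE=\varepsilon^{-1}\cD$ and $\cH=\cB$, set
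\begin{align*}
A(\xi)u&=(-\xi\times\cH,\ \xi\times\cE), & v(u)&=2\,\cE\times\cH,\\
K(v)u&=(\varepsilon(\cB\times v),\ v\times\cD), & \sigma(u)&=2\,\cD\times\cB.
\end{align*}
Then \eqref{eq:Maxwell} reads $\partial_tu+A(\partial)\nabla h(u)=0$. Both matrices are symmetric, with
\[
\jb{A(\xi)u,u}=\xi\cdot v(u),\qquad \jb{K(v)u,u}=v\cdot\sigma(u).
\]
In the variables $(\cE,\cH)$, the matrix $K$ is the matrix $A$ of the crystal with permittivity $\varepsilon^{-1}$. The range of $A(\xi)$ is $\{\xi\cdot\cD=\xi\cdot\cB=0\}$, and on this space
\begin{equation}\label{eq:AK}
A(\xi)K(v)=v\cdot\xi.
\end{equation}

Let $\omega_j(\xi)$ be the four non-zero eigenvalues of $A(\xi)$ in increasing order, so that $|\omega_j|\sim|\xi|$. Let $r_j(\xi)$ be real unit eigenvectors and $\Pi_j(\xi)$ the projections onto them. The Fresnel surface is $\cS=\{\det(1-A(\sigma))=0\}$, and the ray surface is $\{\det(1-K(v))=0\}$. Both are compact and algebraic, so they contain no line segments.

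\begin{lemma}\label{lem:geometry}
\emph{(a)} The $\omega_j$ are simple outside two lines, the optic axes. Near a non-zero point of an axis they have the form $a_0\pm(a_1^2+a_2^2)^{1/2}$, where $(a_0,a_1,a_2)$ are analytic coordinates.

\emph{(b)} Let $|r|=1$. If $A(\sigma)r=r$, then $\sigma=\sigma(r)$ and $K(v(r))r=r$. If $K(v)r=r$, then $v=v(r)$ and $A(\sigma(r))r=r$. Off the axes, $\sigma(r_j)=\xi/\omega_j$ and $v(r_j)=\nabla\omega_j$.

\emph{(c)} There are exactly four vectors $\bar v_i$ for which $1$ is a double eigenvalue of $K(\bar v_i)$. We have $1-K(\bar v_i)=\Gamma_i^2$ with $\Gamma_i\geq0$. The unit circle of $\ker\Gamma_i$ consists of polarizations, and $\sigma$ maps it onto an ellipse $H_i\subset\cS$ that misses the optic axes. The four vectors $\Gamma_ir_j(\xi)$ are orthogonal, and
\begin{equation}\label{eq:rho}
\rho_j^2:=|\Gamma_ir_j|^2=1-\bar v_i\cdot\xi/\omega_j .
\end{equation}
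Near $H_i$ we have $1-\bar v_i\cdot\sigma=X(\sigma)^2$ on $\cS$, where $X$ is an analytic defining function of $H_i$.

\emph{(d)} Unit polarizations satisfy $|\sigma(r)-\sigma(r')|\lesssim|v(r)-v(r')|$, unless $\sigma(r)$ and $\sigma(r')$ both lie in a prescribed neighbourhood of the same $H_i$. Outside the axes and the cones $\R H_i$, the Hessian of $\omega_j$ has rank two. In a bounded affine chart away from these cones, its two singular values are $\sim1$ and $\sim1/\delta$, where $\delta$ is the distance to the axes. Moreover, $|\nabla\Pi_j|\lesssim1/\delta$.
\end{lemma}

\begin{proof}
(a) For $|\xi|=1$, the $\omega_j^2$ are the eigenvalues of the form $\varepsilon^{-1}$ on $\xi^\perp$. They coincide precisely for the two circular sections of the associated ellipsoid. In that case the eigenspace is parametrized by $\cD\in\xi^\perp$. We have $\cH=\omega\,\xi\times\cD$ and $\cE=\omega^2\cD+(e\cdot\cD)\xi$ with some $e\in\xi^\perp$, and $e\ne0$ because $\varepsilon$ has simple spectrum. Hence
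\[
\cE\times\cH=\omega^3|\cD|^2\xi-\omega(e\cdot\cD)\cD .
\]
The three components are linearly independent quadratic forms in $\cD$. So the compression of $A(\cdot)$ to the eigenspace maps $\R^3$ isomorphically onto the symmetric $2\times2$ matrices. Reducing $A$ to an analytic $2\times 2$ block gives (a).

(b) If $A(\sigma)r=r$, then $\cD\cdot\cE=\cB\cdot\cH=\sigma\cdot(\cE\times\cH)$, and so $\sigma\cdot v(r)=1$. Expanding the cross products yields $2\,\cD\times\cB=\sigma$, $\cB\times v(r)=\cE$, and $v(r)\times\cD=\cH$. The converse is the same statement for $\varepsilon^{-1}$. The formula for $\nabla\omega_j$ is first-order perturbation theory.

(c) Apply (a) to $K$. This gives the $\bar v_i$, and $K(\bar v_i)$ has the eigenvalues $1,0,-1$. It also shows that the components of $\sigma$ are independent quadratic forms on $\ker\Gamma_i$. Therefore $H_i$ is an ellipse, and $\sigma$ is injective up to sign on the unit circle. Orthogonality and \eqref{eq:rho} follow from \eqref{eq:AK}. If $H_i$ met an axis, the double eigenspace would equal $\ker\Gamma_i$ by \eqref{eq:rho}, contradicting injectivity. Finally, $r$ and $\sigma$ are Lipschitz functions of each other near $H_i$. Thus $|\Gamma_ir|\sim\operatorname{dist}(\sigma,H_i)$, which gives $X$.

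(d) Away from the $\bar v_i$, the eigenvalue $1$ of $K(v)$ is simple. By (b), $\sigma$ is then a smooth function of $v$. This proves the first claim and bounds both singular values from below. The remaining claims follow from (a).
\end{proof}

The $H_i$ are Hamilton's circles. By (c), the null condition implies
\begin{equation}\label{eq:nullK}
|h_3(u,u',e)|\lesssim(|\Gamma_iu||u'|+|u||\Gamma_iu'|)\,|e|\qquad\text{for } e\in\ker\Gamma_i .
\end{equation}

\subsection{Semialgebraic sets}
All the functions above are semialgebraic. We use two standard facts \cite{BCR,YC}.

\begin{itemize}
\item[(F1)] In a fixed semialgebraic family, the number of connected components is bounded, and points in one component are joined by arcs from a fixed family. A $d$-dimensional member contained in a box has $d$-dimensional measure at most a constant times the product of the $d$ longest sides.
\item[(F2)] A positive semialgebraic function of $\delta_0\in(0,1)$ is at least $\delta_0^L$, for some $L$ and all small $\delta_0$.
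\end{itemize}
By the Tarski--Seidenberg theorem, (F2) turns bounds obtained by compactness into power bounds.

\begin{lemma}\label{lem:area}
Let $E(\delta_0)\subset\R^m\times\R^3$ be a semialgebraic family of compact sets, and let $\mathfrak b\ge0$ be semialgebraic and continuous on each of them. Suppose that all fibres $E_y\subset\R^3$ satisfy $\dim E_y\le2$ and $\dim(E_y\cap\{\mathfrak b=0\})\le1$. Then for every $L$ there is $L'$ such that $E_y\cap\{\mathfrak b\le\delta_0^{L'}\}$ has area at most $\delta_0^L$, for all $y$ and all small $\delta_0$.
\end{lemma}

\begin{proof}
Fix $L_1$. By compactness, for each $\delta_0$ there is $\delta>0$ such that no projection of any $E_y\cap\{\mathfrak b\le\delta\}$ to a coordinate plane contains a disc of radius $\delta_0^{L_1}$. By (F2) we may take $\delta=\delta_0^{L'}$. Each projection then lies within $\delta_0^{L_1}$ of its boundary, whose length is at most $\delta_0^{-C}$. So it has area $O(\delta_0^{L_1-C})$. The claim follows from the area formula and (F1).
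\end{proof}

\subsection{Decay estimates}
Our data will have almost no angular regularity. The next lemma loses only a logarithm of the angular frequency.

\begin{lemma}\label{lem:osc}
Let $\phi$ range over a semialgebraic family of functions on a bounded open set $\Omega\subset\R^2$, smooth outside a fixed point $z_0\in\R^2$. Put $\delta=|z-z_0|$. Suppose that $|\phi|+|\nabla\phi|+\delta|\nabla^2\phi|\lesssim1$, and that $|\det\nabla^2\phi|\gtrsim1/\delta$ wherever $|\phi|+|\nabla\phi|\le c$. Let $G(q,z)$ vanish for $z$ near $\partial\Omega$ and satisfy
\[
|G|+|\partial_qG|+R^{-1}\delta|\nabla_zG|\le\jb{q}^{-2},\qquad R\ge2 .
\]
Then for $\Lambda>0$
\[
\Big|\int_\Omega(\partial_qG)(\Lambda\phi(z),z)\,dz\Big|\lesssim\frac{\log R}{\Lambda},\qquad
|\{|\phi|\le1/\Lambda\}|\lesssim\frac{\log(2+\Lambda)}{\Lambda}.
\]
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is large and that $G=0$ for $|q|\ge c\Lambda/2$. Decompose $\{|\phi|\le c/2\}$ smoothly into the dyadic pieces $|\nabla\phi|\sim s$, $\delta\sim d$. For small $s$, the inverse of $\nabla^2\phi$ is bounded. Applying (F1) to a piece and to its image under $\nabla\phi$, we see that it has area $O(ds^2)$ and that its level curves have length $O(\min(s,d))$. For $s\sim1$ both bounds follow directly from (F1).

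Put $Y=\Lambda ds^2$ and $m=\min(1,d/s)$. The coarea formula bounds the integral over a piece by $m/\Lambda$. An integration by parts along $\nabla\phi/|\nabla\phi|^2$ gains a factor $R/Y$. So each piece contributes
\[
\lesssim\Lambda^{-1}\min(Y,\,m,\,mR/Y).
\]
If either $d$ or $d/s$ is fixed, then $Y$ runs through a geometric sequence. The sum is $O(\Lambda^{-1}\log R)$ for fixed $d$, and $O(\Lambda^{-1}m\log(R/m))$ for fixed $d/s$. The second bound can be summed over $d/s\lesssim1$.

It remains to see that only boundedly many $d$ occur with $s\ll d$. For small $c'$, no component of $\{|\phi|\le c/2,\ |\nabla\phi|\le c'\delta\}$ crosses an annulus $d\le\delta\le2d$. Indeed, the image under $\nabla\phi$ of a crossing arc from (F1) would have length $O(c'd)$, and then so would the arc. Since the number of components is bounded, the first estimate follows. The second follows in the same way without integration by parts, because $Y\lesssim\Lambda$.
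\end{proof}

For $t\ge1$ we set $y_i=x-t\bar v_i$ and
\[
W=\jb{x/t}^{-1}\sum_{l}(t\jb{y_l})^{-1/2},\qquad W_i=\jb{x/t}^{-1}\sum_{l\ne i}(t\jb{y_l})^{-1/2}.
\]
Note that $W^2\lesssim1/t$, and that $W_i\sim1/t$ near the $i$-th ray.

\begin{proposition}\label{prop:linear}
Let $t\ge1$ and $|x|\lesssim t$.

\emph{(a)} For $\kappa>0$ we have
\[
\int_{\mathbb S^2}\jb{\kappa(x\cdot z-t\omega_j(z))}^{-1}dz\lesssim\jb{1/\kappa}\log^2(2+\kappa t)\,W .
\]
If the factor $|\Gamma_i\Pi_j(z)|$ is inserted, $W$ can be replaced by $W_i$.

\emph{(b)} Let $f$ be divergence-free and supported in $|x|\lesssim R$, with $|\xi|\jb{\xi}^6|(\xi\cdot\nabla)^l\hat f|\le1$ for $l\le2$. Then
\[
|e^{-tA(\partial)}f|\lesssim W\log(2+R),\qquad|\Gamma_ie^{-tA(\partial)}f|\lesssim W_i\log(2+R).
\]
\end{proposition}

\begin{proof}
Parametrize a cross-section of a conic set by $\xi(z)$, and let $\phi=x\cdot\xi(z)/t-\omega_j(\xi(z))$. In (b), consider the part of the wave with frequency $\sim\kappa$, and integrate in the radial variable. Up to a bounded factor, the result is $\kappa^2\jb{\kappa}^{-6}$ times an integral as in Lemma \ref{lem:osc}, with $\Lambda=\kappa t$ and with $2+\kappa R$ in place of $R$. Here we applied Bernstein's inequality to $\xi^\beta(\xi\cdot\nabla)^l\hat f$, $1\le|\beta|\le7$. Part (a) follows by summing dyadic sublevel estimates.

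In an affine chart we have $|x/t-\nabla\omega_j|\lesssim|\phi|+|\nabla\phi|$. If $x/t$ stays away from all $\bar v_i$, Lemma \ref{lem:osc} therefore applies by Lemma \ref{lem:geometry}(d). It gives $(\kappa t)^{-1}$ times the logarithms.

Now let $y=y_i$ satisfy $|y|\ll t$. By \eqref{eq:rho}, $|\phi|\gtrsim1$ unless $\xi/\omega_j$ is close to $H_i$. There we use the cross-section $\pm\cS$ with semialgebraic coordinates $(X,z')$, so that
\[
\pm t\phi=y\cdot\sigma(X,z')-tX^2 .
\]
Put $\varrho=\jb{y}$ and $X_0=(\varrho/t)^{1/2}$. Note that $\Gamma_i\Pi_j$ is $X$ times a smooth function.

On $|X|\gg X_0$ we have $|t\phi|\gtrsim tX^2$. Direct integration gives $\kappa^{-1}(t\varrho)^{-1/2}$. With the factor $|X|$ it gives $(\kappa t)^{-1}$, up to a logarithm in (a).

On $|X|\lesssim X_0$ the trivial bound suffices if $|y|\le1$. Otherwise we substitute $X=X_0X'$. The phase becomes $\varrho$ times
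\[
g(z')-X'^2+O_{C^2}(X_0),\qquad g=\varrho^{-1}y\cdot\sigma(0,z').
\]
Since $H_i$ is an ellipse in a plane not containing $0$, we have $|g|+|g'|+|g''|\gtrsim1$. Hence Lemma \ref{lem:osc} applies with $\Lambda=\kappa\varrho$ and $\delta\sim1$. Up to the logarithms it gives $X_0/(\kappa\varrho)=\kappa^{-1}(t\varrho)^{-1/2}$. The factor $\Gamma_i\Pi_j$ gains another $X_0$.
\end{proof}

\section{Reduction to three estimates}\label{sec:reduction}

From now until the end of Section \ref{sec:pointwise} we assume \eqref{eq:null}. Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=1$ on $(-\infty,1]$ and $\vartheta=0$ on $[2,\infty)$. For $\ell\ge1$ consider the truncated problem
\begin{equation}\label{eq:trunc}
\partial_tu+A(\partial)(u+Q)=0,\quad u(0)=u_0,\qquad Q=\vartheta(t/\ell)(\nabla h(u)-u).
\end{equation}
It is symmetrizable hyperbolic. Small solutions are divergence-free, supported in $|x|\lesssim\jb{t}$, and free for $t\ge2\ell$. Below, $u$ is a global smooth solution to \eqref{eq:trunc}, and all estimates are uniform in $\ell$.

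Let $Z^\alpha$ denote words of length $|\alpha|$ in $\partial_t$, $\partial_{x_l}$, and $S$. Then
\begin{equation}\label{eq:commuted}
\partial_tZ^\alpha u+A(\partial)(Z^\alpha u+Z^\alpha Q)=0 .
\end{equation}
Take $\chi\in C_c^\infty([\frac12,2])$ with $\sum_{T=2,4,\dots}\chi(t/T)=1$ for $t\ge2$, and let $Q_T=\chi(t/T)Q$. We measure the radiation of a source $G$ by
\begin{align*}
\cF G(\lambda,\xi)&=\int e^{it(\lambda+A(\xi))}A(\xi)\hat G(t,\xi)\,dt=\sum_j\omega_j\Pi_j\tilde G(-\omega_j-\lambda,\xi),\\
\|G\|_T&=\sup_{\lambda\in\R}\big\||\xi|\,\cF G(\lambda,\xi)\big\|_{L^p(|\xi|\ge T^a|\lambda|)} .
\end{align*}
The constants $1\gg a\gg k\gg\eta>0$ and $p\gg1/k$ will be chosen depending only on the linear crystal. Exponents denoted by $C$, $C_1$, $c$, $L$ are independent of them and of the number of derivatives. We define
\begin{align*}
\cP(m,\eta)&=\max_{|\alpha|\le m}\ \sup_{t\ge1,\,x}\ t^{-\eta}\Big(\frac{|Z^\alpha u|}{W}+\sum_i\frac{|\Gamma_iZ^\alpha u|}{W_i}\Big),\\
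\cR(m,\eta)&=\max_{|\alpha|\le m}\ \sup_T\ T^{k-\eta}\|Z^\alpha Q_T\|_T .
\end{align*}
These quantities are finite by Proposition \ref{prop:linear}(b) and the truncation.

In the following statements $n$ is large, $N_0=4n$, $\epsilon_0$ is small depending on $n$, and $\epsilon=\epsilon_0^{2/3}$. Implicit constants may depend on $n$.

\begin{proposition}\label{prop:energy}
There is $\gamma$, independent of $n$, such that $\cP(n,0)\le\epsilon$ implies $|Z^\alpha u|\lesssim\epsilon_0\jb{t}^\gamma$ for $|\alpha|\le2n-24$.
\end{proposition}

\begin{proposition}\label{prop:radiation}
If $\cP(n+40,\eta)+\cR(n+40,\eta)\lesssim\epsilon$, then $\cR(n,0)\lesssim\epsilon^2$.
\end{proposition}

\begin{proposition}\label{prop:pointwise}
If $\cP(n,0)+\cP(n+40,\eta)\lesssim\epsilon$ and $\cR(n+40,\eta)\lesssim\epsilon^2$, then $\cP(n,0)\lesssim\epsilon_0$.
\end{proposition}

\begin{proof}[Proof of global existence and of \eqref{eq:decay}]
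We first interpolate. For parameters in $[0,1]$, the flows of the vector fields change $t$, $W$, $W_i$, and $\|\cdot\|_T$ by bounded factors. Let $x_m$ be $\cP(m,\eta\frac{m-n}{40})$ or $\cR(m,\eta\frac{m-n}{40})$, for $n\le m\le2n-30$. Taylor's formula along the flows, with step $bt^{-\eta/40}$ or $bT^{-\eta/40}$, gives
\[
x_m\lesssim b^{-1}x_{m-1}+b\,x_{m+1}\qquad\text{for all } 0<b\le1 .
\]
Consequently $x_m\lesssim x_n+x_{2n-30}$.

Fix $n\ge\max(s,100)$ with $\eta(n-30)/40\ge\gamma+6$. If $\cP(n,0)\le\epsilon$, Proposition~\ref{prop:energy} gives $x_{2n-30}\lesssim\epsilon_0$ in the case of $\cP$ and $x_{2n-30}\lesssim\epsilon^2$ in the case of $\cR$. Thus
\[
\cP(n+40,\eta)\lesssim\epsilon,\qquad\cR(n+40,\eta)\lesssim\cR(n,0)+\epsilon^2 .
\]
Propositions \ref{prop:radiation} and \ref{prop:pointwise} now show that
\begin{equation}\label{eq:bootstrap}
\cP(n,0)+\cR(n,0)\le\epsilon\quad\Longrightarrow\quad\cP(n,0)+\cR(n,0)\lesssim\epsilon_0\ll\epsilon .
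\end{equation}

Consider the set of $\ell\ge1$ for which \eqref{eq:trunc} has a global smooth solution satisfying the hypothesis of \eqref{eq:bootstrap}. It contains $1$ by the local theory and Proposition \ref{prop:linear}(b). On compact time intervals, solutions depend continuously on $\ell$ in every Sobolev norm. By Proposition \ref{prop:linear}(b), $\cP(n,0)$ is then continuous in $\ell$, and so is $\cR(n,0)$. Hence the set is open by \eqref{eq:bootstrap}. It is closed because the uniform Lipschitz bound controls all Sobolev norms on compact time intervals.

So the set is $[1,\infty)$. Since \eqref{eq:trunc} agrees with \eqref{eq:Maxwell} for $t\le\ell$, the claim follows. Scattering is shown in Section \ref{subsec:conclusion}.
\end{proof}

\section{Estimates for the wave action}\label{sec:energy}

This section proves Proposition \ref{prop:energy}. Let $N=2n-20$ and $T\ge8$. For a weight $\varpi(\zeta)$ we write $\|f\|_\varpi=\|\varpi\tilde f\|_{L^2(\R^4)}$, and we abbreviate $\|f\|=\|f\|_{|\xi|^{-1/2}}$.

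Take a smooth $\chi_0$ that vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. Put
\begin{gather*}
U^\alpha=\chi_0(t/T)e^{-t/T}Z^\alpha u,\qquad F^\alpha=\chi_0'(t/T)e^{-t/T}Z^\alpha u,\\
\cN^2=\sum_{|\alpha|\le N}\|1_{t\ge T/2}\,e^{-t/T}Z^\alpha u\|^2<\infty .
\end{gather*}
We shall prove that, with $C_0$ independent of $n$,
\begin{equation}\label{eq:action}
\|U^\alpha\|^2\le C_0\|F^\alpha\|^2+O(\epsilon)\,\cN^2,\qquad|\alpha|\le N .
\end{equation}
Let $I(T)=\sum_{|\alpha|\le N}\int_T^{2T}\|Z^\alpha u\|_{\dot H^{-1/2}}^2dt$. Summing \eqref{eq:action} over $\alpha$ and absorbing, we obtain $I(T)\le2^{2\gamma}I(T/2)$ with $\gamma$ independent of $n$. The proposition then follows from the local theory and Sobolev embedding.

\subsection{Structure of the coefficients}
By \eqref{eq:commuted} and the chain rule,
\begin{equation}\label{eq:U}
(\partial_t+T^{-1})U^\alpha+A(\partial)(U^\alpha+G^\alpha)=T^{-1}F^\alpha,\qquad G^\alpha=mU^\alpha+\sum_{|\beta|<N}c_{\alpha\beta}U^\beta .
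\end{equation}
Here $m=\partial_uQ$ is symmetric. Each coefficient $c\in\{m,c_{\alpha\beta}\}$ involves at most $N/2$ vector fields applied to $u$. It is a combination of matrices $h_3(Z^{\beta'}u,\cdot,\cdot)$, up to terms of size $\epsilon^2W^2\lesssim\epsilon^2/t$.

Thus $c=O(\epsilon W)$, and by \eqref{eq:nullK} the compression of $c$ to $\ker\Gamma_i$ is $O(\epsilon W_i)$. The same holds after applying ten more vector fields. In particular $\|c\|_{L^\infty_x}+\|\nabla c\|_{L^3_x}\lesssim\epsilon$. So $c$ acts on $L^2$ and $\dot H^1$, and hence on $\dot H^{\pm1/2}$, with norm $O(\epsilon)$. This gives $\|G^\alpha\|\lesssim\epsilon\cN$.

Using a partition of unity in $x/t$, we can write for $t\ge T/2$
\begin{equation}\label{eq:coeff}
c=\epsilon T^{-1}b_0+\epsilon T^{-1/2}\sum_i(\Gamma_ib_i+b_i'\Gamma_i).
\end{equation}
The matrix $b_0$ has ten bounded derivatives on $\R^4$. The matrices $b_i,b_i'$ are supported in $\{t\ge T/4,\ |y_i|\le c_1t\}$, where $c_1$ is small. For $c=m$, we can take $b_0$ symmetric and $b_i'=b_i^*$.

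Fix $i$ and drop it from the notation. We use the coordinates $(s,y)=(t,x-t\bar v)$, with dual variables $(\tau',\xi)$, where $\tau'=\tau+\bar v\cdot\xi$. Since $t\partial_s=S-y\cdot\nabla$, both $b$ and $b'$ satisfy
\begin{equation}\label{eq:b}
|\partial_s^l\partial_y^\beta b|\lesssim\jb{y}^{-1/2}\min(1,\jb{y}/T)^l,\qquad l+|\beta|\le10 .
\end{equation}
Let $\chi_{y_0}$ denote the translates of a fixed bump function of $y$.

\begin{lemma}\label{lem:mult}
Suppose that $\varpi(\zeta+\zeta_1)\lesssim\varpi(\zeta)\jb{T\tau_1'}^{1/2}\jb{\zeta_1}^2$ for all $\zeta,\zeta_1$. Then
\[
\|f\|_\varpi^2\sim\int\|\chi_{y_0}f\|_\varpi^2\,dy_0,\qquad\|bf\|_\varpi\lesssim\|f\|_\varpi .
\]
The second estimate also holds for functions whose derivatives with respect to $T\partial_s$ and $\partial_y$ are bounded.
\end{lemma}

\begin{proof}
By Plancherel's theorem in $y_0$, the integral is a multiple of $\int|\tilde f|^2(\varpi^2*_\xi|\hat\chi|^2)\,d\zeta$, where $\chi$ is the bump function. The convolution is comparable to $\varpi^2$.

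So we may localize $b$ to $|y-y_0|\lesssim1$. Tile Fourier space by boxes with side $\min(1,\jb{y_0}/T)$ in $\tau'$ and side $1$ in $\xi$, indexed by $\mathbf n\in\mathbb Z^4$. By \eqref{eq:b}, multiplication by $b$ maps box $\mathbf n'$ to box $\mathbf n$ with $L^2$ norm $\lesssim\jb{y_0}^{-1/2}\jb{\mathbf n-\mathbf n'}^{-8}$. The weights on these boxes differ by a factor $\lesssim\jb{y_0}^{1/2}\jb{\mathbf n-\mathbf n'}^{5/2}$. Schur's test gives the estimate. The last claim is the same argument with $1$ in place of $\jb{y_0}$.
\end{proof}

The lemma applies to $\jb{\xi}^{\pm1/2}$ and to $\varpi_0^{\pm1}$, where
\[
\varpi_0=(T|\tau'|+\jb{\xi})^{1/2}.
\]

\subsection{Elliptic estimates near a singular ray}
Let $V^\alpha=\psi(y/t)U^\alpha$, where $\psi=1$ on the ball of radius $2c_1$ and $\psi=0$ outside the ball of radius $3c_1$.

\begin{lemma}\label{lem:elliptic}
Choose $c_0>0$ with $2c_0|\xi|\le|\omega_j(\xi)|$. For $V=V^\alpha$, $|\alpha|\le N$, there is $g\geq0$ with $\|g\|_{L^2}\lesssim\cN$ such that
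\begin{align}
T^{1/2}|\Gamma\tilde V|&\lesssim\varpi_0\,g&&\text{everywhere},\label{eq:e1}\\
T^{1/2}|\Gamma\tilde V|+\varpi_0|\xi|^{-1/2}|\tilde V|&\lesssim\jb{\xi}^{1/2}g&&\text{if }\tau\tau'\le0,\label{eq:e2}\\
T^{1/2}|\tilde V|&\lesssim\jb{\xi}^{1/2}g&&\text{if }|\tau|\le c_0|\xi|.\label{eq:e3}
\end{align}
The same holds for $V=\psi F^\alpha$.
\end{lemma}

\begin{proof}
We have $\partial_tV+A(\partial)(V+\psi G^\alpha)=f/T$, and the two divergences of $V$ equal $f'/T$, where $\|f\|+\|f'\|\lesssim\cN$. By \eqref{eq:coeff},
\[
\psi G^\alpha=\epsilon T^{-1}P_0+\epsilon T^{-1/2}(\Gamma P_1+P_2).
\]
Here $P_0$, $P_1$, $P_2$ are sums of terms $b_0V^\beta$, $bV^\beta$, $b'\Gamma V^\beta$, respectively, with $|\beta|\le N$. Define
\[
g=|\xi|^{-1/2}(|\tilde V|+|\tilde f|+|\tilde f'|)+\jb{\xi}^{-1/2}(|\tilde P_0|+|\tilde P_1|)+\epsilon T^{1/2}\varpi_0^{-1}|\tilde P_2| .
\]
Put $\nu=\varpi_0(T|\xi|)^{-1/2}\ge T^{-1/2}$ and $\tilde V_j=\Pi_j\tilde V$. Since $|\Pi_j\Gamma|=\rho_j$, the equation and \eqref{eq:rho} give
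\begin{equation}\label{eq:symbol}
\Big|1+\frac{\tau}{\omega_j}\Big||\tilde V_j|\lesssim T^{-1/2}\jb{\xi}^{1/2}(\rho_j+\nu)\,g,\qquad1+\frac{\tau}{\omega_j}=\rho_j^2+\frac{\tau'}{\omega_j}.
\end{equation}

The component of $\tilde V$ in $\ker A(\xi)$ is $\lesssim\min(|\tilde V|,|\tilde f'|/(T|\xi|))\le T^{-1/2}g$. It satisfies all three claims, because $|\tau'|\lesssim|\xi|$ when $\tau\tau'\le0$. We turn to $\tilde V_j$.

If $\rho_j\lesssim\nu$, then \eqref{eq:e1} follows from $|\tilde V|\le|\xi|^{1/2}g$. Otherwise $|1+\tau/\omega_j|\ge\rho_j^2/2$, and it follows from \eqref{eq:symbol}.

Let $\tau\tau'\le0$. Then $\tau'\omega_j\ge0$ or $\tau\omega_j\ge0$. In both cases $|1+\tau/\omega_j|\gtrsim\rho_j^2+|\tau'|/|\xi|$. Hence either $|1+\tau/\omega_j|\gtrsim(\rho_j+\nu)^2$ or $(\rho_j+\nu)^2\lesssim\jb{\xi}/(T|\xi|)$. Each alternative gives $T^{1/2}(\rho_j+\nu)|\tilde V_j|\lesssim\jb{\xi}^{1/2}g$, which is \eqref{eq:e2}.

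Estimate \eqref{eq:e3} is trivial for $|\xi|\le1/T$. For $|\xi|\ge1/T$ it follows from \eqref{eq:symbol}, since then $\nu\lesssim1$.

Finally, Lemma \ref{lem:mult} yields $\|g\|_{L^2}\lesssim\cN+\epsilon T^{1/2}\sum_\beta\|\Gamma V^\beta\|_{1/\varpi_0}$. By \eqref{eq:e1}, the last term is absorbed after summing over $\alpha$. The proof is unchanged if $\chi_0$ is replaced by $\chi_0'$.
\end{proof}

Next we trade a derivative for the scaling field.

\begin{lemma}\label{lem:trade}
For $|\beta|<N$ we have $T^{1/2}\|b'\Gamma V^\beta\|_{\jb{\xi}^{1/2}}+\|bV^\beta\|_{\varpi_0}\lesssim\cN$.
\end{lemma}

\begin{proof}
Let $\varrho=\jb{y_0}$. The elementary inequality $\varpi_0\jb{\xi}^{1/2}\le\varrho^{1/2}(\jb{\xi}+T|\tau'|/\varrho)$ and \eqref{eq:b} imply
\begin{align*}
\|\chi_{y_0}b'\Gamma V^\beta\|_{\jb{\xi}^{1/2}}&\lesssim\sum_Y\|Y(\chi_{y_0}\Gamma V^\beta)\|_{1/\varpi_0},\\
\|\chi_{y_0}bV^\beta\|_{\varpi_0}&\lesssim\sum_Y\|Y(\varrho^{1/2}\chi_{y_0}bV^\beta)\|_{\jb{\xi}^{-1/2}},
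\end{align*}
where $Y\in\{1,\nabla,\varrho^{-1}T\partial_s\}$. Let $S\beta$ and $\nabla\beta$ label the words $SZ^\beta$ and $\nabla Z^\beta$. Since $S$ annihilates $\psi(y/t)$,
\[
T\partial_sV^\beta=\frac Tt(V^{S\beta}-y\cdot\nabla V^\beta)-V^\beta+\psi F^\beta,\qquad\|\nabla V^\beta-V^{\nabla\beta}\|\lesssim\cN/T .
\]
The factor $\varrho^{-1}$ compensates $y$. We integrate the squares in $y_0$ and use Lemma \ref{lem:mult} and \eqref{eq:e1}.
\end{proof}

\subsection{Proof of \eqref{eq:action}}
Let $\varphi(\zeta)$ be real, homogeneous of degree zero, smooth for $\zeta\ne0$, and equal to $\operatorname{sgn}\tau$ for $|\tau|\ge c_0|\xi|$. We drop $\alpha$. Apply $A(\xi)^{-1}$ to the Fourier transform of \eqref{eq:U} on the range of $A(\xi)$, divide by $i$, and pair with $\varphi\tilde U$. The imaginary part gives
\[
|\jb{A^{-1}\tilde U,\varphi\tilde U}|\le T|\operatorname{Im}\jb{\tilde G,\varphi\tilde U}|+|\jb{A^{-1}\tilde F,\varphi\tilde U}| .
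\]
Where $|\tau+\omega_j|\le|\omega_j|/2$, we have $\varphi/\omega_j=-1/|\omega_j|$. Elsewhere \eqref{eq:U} gives $|\Pi_j\tilde U|\le2|\tilde G|+|\tilde F|$. Therefore \eqref{eq:action} reduces to
\[
T|\operatorname{Im}\jb{G,\varphi(D)U}|\lesssim\epsilon\cN^2 .
\]

We insert \eqref{eq:coeff}. Recall that the commutator of $\varphi(D)$ with a function having ten bounded derivatives maps $H^{-1/2}(\R^4)$ to $H^{1/2}(\R^4)$. This handles the symmetric part $b_0$ of $m$. The parts $b_0$ of $c_{\alpha\beta}$ are handled by $\|U^\beta\|_{\jb{\xi}^{1/2}}\lesssim\cN$, $|\beta|<N$.

In the terms belonging to one ray we may replace $U$ by $V$. Indeed, the supports of $b,b'$ are at distance $\gtrsim T$ from that of $U-V$. There $\varphi(D)$ acts on $U-V$ like a multiplier of size $\jb{T\zeta}^{-2}$, so the error is $O(T^{-1/2}\cN)$ in the norm with weight $\jb{\xi}^{1/2}$.

By Lemma \ref{lem:trade} and \eqref{eq:e1}, for $|\beta|<N$,
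\[
|\jb{(\Gamma b+b'\Gamma)V^\beta,\varphi(D)V}|\lesssim\|bV^\beta\|_{\varpi_0}\|\Gamma V\|_{1/\varpi_0}+\|b'\Gamma V^\beta\|_{\jb{\xi}^{1/2}}\|V\|\lesssim T^{-1/2}\cN^2 .
\]
It remains to show that
\begin{equation}\label{eq:creation}
|\jb{[\Gamma b+b^*\Gamma,\varphi(D)]V,V}|\lesssim T^{-1/2}\cN^2 .
\end{equation}

Split $V=V_++V_-+V_0$, where $\tilde V_\pm$ is the restriction of $\tilde V$ to $\pm\tau>c_0|\xi|$. The terms containing $V_0$ are bounded by the commutator estimate and \eqref{eq:e3}. The terms $(V_+,V_+)$ and $(V_-,V_-)$ vanish. Up to conjugation and the reflection $\zeta\mapsto-\zeta$, only $\jb{b^*\Gamma V_+,V_-}$ is left. Consider the weight
\[
\varpi=\jb{T\max(\tau',0)}^{1/2}\jb{\tau}^{\operatorname{sgn}\tau}.
\]
Both $\varpi$ and $1/\varpi$ satisfy the hypothesis of Lemma \ref{lem:mult}. Using \eqref{eq:e1} for $\tau'>0$ and \eqref{eq:e2} for $\tau'\le0$, we find $\|\Gamma V_+\|_{1/\varpi}\lesssim T^{-1/2}\cN$. Using \eqref{eq:e2} for $\tau'>0$ and $\varpi\lesssim\jb{\xi}^{-1}$ for $\tau'\le0$, we find $\|V_-\|_\varpi\lesssim\cN$. Lemma \ref{lem:mult} now yields \eqref{eq:creation}, and Proposition \ref{prop:energy} is proved.
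\hfill$\Box$

\section{Estimates for the radiated waves}\label{sec:radiation}

This section proves Proposition \ref{prop:radiation}. The claim is clear for bounded $T$, so we let $T$ be large and $t\in[T/2,2T]$.

\subsection{Decomposition of the solution}
Let $\mathfrak k$ be defined by requiring $\int e^{-i\lambda s}\mathfrak k(\lambda)d\lambda$ to be $1_{s>0}$ times a test function that equals $1$ on $[-4,4]$. Then $\mathfrak k$ is a symbol of order $-1$, and $\mathfrak k(\lambda)=i/(2\pi\lambda)+O(|\lambda|^{-\infty})$. From now on, $\psi\in C_c^\infty([-1,1])$ is even and equals $1$ on $[-\frac12,\frac12]$.

For $|\alpha|\le n+8$, Duhamel's formula gives
\begin{equation}\label{eq:decomp}
Z^\alpha u=\sum_{1\le R\le2T}\int e^{-i\lambda t}e^{-tA(\partial)}f_{R,\lambda}\,d\nu_R(\lambda)+w ,
\end{equation}
where $R$ is dyadic and the terms are as follows.
\begin{itemize}
\item For $R\le T/4$, $\nu_R$ is the Dirac mass at $0$, and $f_{R,0}$ is supported in $|x|\lesssim R$. The function $f_{1,0}$ is generated by $u_0$ and by $Q-\sum_{R\ge2}Q_R$. For $R\ge2$ we have $\hat f_{R,0}=-i\cF(Z^\alpha Q_R)(0,\cdot)$.
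\item For $R\in\{T/2,T,2T\}$, $d\nu_R=R\,\mathfrak k(R\lambda)d\lambda$ and $\hat f_{R,\lambda}=-i\psi(R^a\lambda/|\xi|)\cF(Z^\alpha Q_R)(\lambda,\xi)$.
\item The non-resonant part is $w=\sum_{T/2\le R\le2T}M_R(D)Z^\alpha Q_R$, where
\end{itemize}
\begin{equation}\label{eq:M}
M_R=-2\pi i\sum_jR\,\mathfrak k(-R(\tau+\omega_j))\Big(1-\psi\Big(R^a\frac{\tau+\omega_j}{|\xi|}\Big)\Big)\omega_j\Pi_j .
\end{equation}

\begin{lemma}\label{lem:decomp}
Let $\cP(n+40,\eta)\lesssim\epsilon$. Put $\epsilon_1=\epsilon_0+\cR(n+40,\eta)$ and $k_1=k-\eta-18/p$. For $l\le2$ and $|\beta|\le8$ we have
\begin{gather}
\big\||\xi|\jb{\xi}^{20}(\lambda\partial_\lambda+\xi\cdot\nabla)^l\hat f_{R,\lambda}\big\|_{L^q_\xi}\lesssim\epsilon_1\begin{cases}R^{-k+\eta},&q=p,\\R^{-k_1},&q=\infty,\end{cases}\label{eq:f}\\
|Z^\beta w|\lesssim\epsilon^2T^{C_1a}W^2 .\label{eq:w}
\end{gather}
\end{lemma}

\begin{proof}
For $R=1$, \eqref{eq:f} follows from the local theory. Otherwise the $L^p$ bound is the definition of $\cR$, since $\cF(SG)=-(\lambda\partial_\lambda+\xi\cdot\nabla+3)\cF G$. The relevant sources $G$ are $O(\epsilon^2)$ together with two derivatives, so $|\xi|\cF G$ has Lipschitz constant $O(\epsilon^2R^5)$ in $\xi$. On the exterior of any ball,
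\[
\|F\|_\infty\lesssim\|F\|_p^{p/(p+3)}\operatorname{Lip}(F)^{3/(p+3)}.
\]
This gives the $L^\infty$ bound.

The symbol $M_R$ is $A(\xi)$ times a smooth function of $|\xi|$ and of the symmetric matrix $\tau+A(\xi)$. The cutoff $\psi$ vanishes when $|\tau|\gg|\xi|$. Hence $M_R$ is smooth for $\zeta\neq0$, with $|\partial^\beta M_R|\lesssim T^{a(1+|\beta|)}|\zeta|^{-|\beta|}$. The same bounds hold for $(\zeta\cdot\nabla)^lM_R$, the symbols which arise from commuting with $S$.

The part of the kernel at frequency $|\zeta|\sim\kappa$ is thus $O(T^{Ca}\kappa^4\jb{\kappa(t,x)}^{-10})$. The sources are $O(\epsilon^2T^{2\eta}W^2)$ and are supported in $t\sim T$, $|x|\lesssim T$. Each dyadic $\kappa\in[1/T,1]$ contributes $O(\epsilon^2T^{Ca}W^2)$. So does the sum over $\kappa<1/T$, and so does the sum over $\kappa>1$ after using one more derivative.
\end{proof}

On the support of $\hat f_{R,\lambda}$ we have $|\lambda|\lesssim T^{-a}|\xi|$. So one factor $\jb{\xi}^{-1}$ in \eqref{eq:f} can be replaced by $\jb{\lambda}^{-1}$, and $\int\jb{\lambda}^{-1}d|\nu_R|\lesssim\log T$.

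\subsection{Terms of higher order}
Let $|\alpha|\le n$. We write $Z^\alpha Q_T=G_2+G_3$. Here $G_2$ is a sum of terms $\chi_1(t/T)h_3(u_1,u_2,\cdot)$, where $\chi_1$ is a bump function and $u_1,u_2$ are sums as in \eqref{eq:decomp} without $w$. By \eqref{eq:w}, the remainder satisfies
\begin{equation}\label{eq:G3}
|Z^\beta G_3|\lesssim\epsilon^2T^{Ca}W^2\Big(W^2+\sum_{|\beta'|\le n+8}|Z^{\beta'}u|\Big),\qquad|\beta|\le8 .
\end{equation}

Fix $\zeta$ with $|\tau|\lesssim|\xi|$, and put $q=\tau t+\xi\cdot x$. We claim that the solution does not concentrate near the hyperplane $q=0$:
\begin{equation}\label{eq:slab}
\int_{T/2}^{2T}\!\!\int\jb{q}^{-2}|Z^{\beta'}u|^2\,dx\,dt\lesssim\jb{1/|\xi|}\,T^{1-c}.
\end{equation}
With $W^4$ in place of $|Z^{\beta'}u|^2$, the integral is $O(|\xi|^{-1}T^{-1}\log T)$. This takes care of $w$, and it remains to consider a free wave in \eqref{eq:decomp}.

The ray surface contains no open piece of a plane. By Lemma \ref{lem:area}, the frequencies $\xi'$ with $|\tau+\xi\cdot\nabla\omega_j(\xi')|\le T^{-1/2}|\xi|$ therefore fill a solid angle $O(T^{-2c})$. By \eqref{eq:f} they carry energy $O(T^{-2c})$. The remaining frequencies have a trace on each hyperplane $q=\mathrm{const}$ with squared $L^2$ norm $O(T^{1/2})$. This follows from Plancherel's theorem on the hyperplane, since the change of variables has Jacobian at least $T^{-1/2}$ and bounded multiplicity. Thus \eqref{eq:slab} holds.

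Since $Se^{-iq}=-iqe^{-iq}$, integration by parts gives
\[
|\tilde G_3(\zeta)|\lesssim\jb{\xi}^{-6}\sum_{|\beta|\le8}\iint\jb{q}^{-2}|Z^\beta G_3|\,dx\,dt .
\]
By \eqref{eq:G3}, \eqref{eq:slab}, and the Cauchy--Schwarz inequality, $\|G_3\|_T\lesssim\epsilon^2T^{Ca-c/2}\log T$. This is $O(\epsilon^2T^{-k})$ if $a$ is small.

\subsection{The resonant set}
To estimate $G_2$, consider frequencies $\xi_3=\xi_1+\xi_2$ and choose an eigenvalue branch for each. For the rest of this section, $\omega_l$, $r_l$, $\sigma_l$, $v_l$ denote the quantities belonging to $\xi_l$. We regard $\xi_3$ as fixed and put
\[
\Phi=\omega_3-\omega_1-\omega_2,\qquad\mathfrak m=\omega_3h_3(r_1,r_2,r_3),\qquad d=|\sigma_1-\sigma_2| .
\]
Then $\nabla_{\xi_1}\Phi=v_2-v_1$. For $|\lambda|\ll|\xi_3|$ define the kernel
\[
J_\lambda=\frac{|\xi_3|\jb{\xi_3}^4\,|\mathfrak m|}{|\xi_1||\xi_2|\jb{\xi_1}^{10}\jb{\xi_2}^{10}}\cdot\frac{T}{\jb{T(\Phi+\lambda)}} .
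\]
Let $\Omega(\delta_0)$ be the set where $\delta_0\le|\xi_l|\le1/\delta_0$ for $l=1,2,3$.

\begin{lemma}\label{lem:Schur}
We have $\int J_\lambda\,d\xi_1\lesssim\log^2T$. The complement of $\Omega(\delta_0)$ contributes $O(\delta_0^{1/2}\log^2T)$.
\end{lemma}

\begin{proof}
Restrict to $\min(|\xi_1|,|\xi_2|)\sim\kappa$ and $\max(|\xi_1|,|\xi_2|)\sim\kappa'$. Then $|\xi_3|\lesssim\kappa'$, and $\xi_1$ lies in one of two balls of radius $O(\kappa)$. Both claims follow by dyadic summation from
\begin{equation}\label{eq:dyadic}
\int|\mathfrak m|\frac{T\,d\xi_1}{\jb{T(\Phi+\lambda)}}\lesssim(\kappa\kappa')^{3/2}\log^2(T\jb{\kappa'}).
\end{equation}

\emph{Case 1: $\sigma_1$ and $\sigma_2$ are not close to the same $H_i$.} Then $|\nabla\Phi|\gtrsim d$ by Lemma \ref{lem:geometry}(d). If $d\lesssim s$, then $|\xi_1\times\xi_3|\lesssim\kappa\kappa's$, so $\xi_1$ lies in a tube of radius $O(\kappa\kappa's/|\xi_3|)$. By (F1), the level sets of $\Phi$ have area $O(\kappa^2\kappa's/|\xi_3|)$ in this tube.

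We use $|\mathfrak m|\lesssim|\xi_3|$ and the coarea formula. Each dyadic region $d\sim s\ge(T\jb{\kappa'})^{-1}$ contributes $O(\kappa^2\kappa'\log(T\jb{\kappa'}))$. The region of smaller $d$ is estimated by its volume.

\emph{Case 2: $\sigma_1$ and $\sigma_2$ are close to $H_i$.} Near $H_i$ the polarization is locally a smooth function of $\sigma$. The function $h_3(r_1,r_2,r_3)$ is symmetric and vanishes on the diagonal, so its first derivatives vanish there as well. Hence
\begin{equation}\label{eq:second}
|h_3(r_1,r_2,r_3)|\lesssim d^2+|\sigma_1-\sigma_3|^2 .
\end{equation}
Note that $\xi_3=(\omega_1+\omega_2)\sigma_1+O(\kappa'd)$. If $\kappa'd\ll|\xi_3|$, it follows that either $|\Phi|\gtrsim|\xi_3|$ or $|\sigma_1-\sigma_3|\lesssim\kappa'd/|\xi_3|$. In all cases we obtain
\[
|\mathfrak m|\lesssim\kappa'd+|\Phi+\lambda| .
\]
The last term contributes $O(\kappa^3)$.

Put $X_l=|\omega_l|^{1/2}X(\sigma_l)$ for $l=1,2$. By Lemma \ref{lem:geometry}(c),
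\[
\Phi=\omega_3-\bar v_i\cdot\xi_3\pm X_1^2\pm X_2^2 .
\]
The gradient of $X_l$ has length $\sim|\xi_l|^{-1/2}$ and direction $\pm\mathbf n(\sigma_l)$. Here $\mathbf n$ is a smooth unit vector, which along $H_i$ is normal to the cone $\R H_i$. The map $\sigma\mapsto(v,\R\mathbf n)$ is an embedding near $H_i$. Indeed, on $H_i$ the kernel of $dv$ is the tangent line of $H_i$, and $\R\mathbf n$ embeds $H_i$ because the cone is non-degenerate. Therefore
\[
d\lesssim|\nabla\Phi|+|\mathbf n(\sigma_1)\times\mathbf n(\sigma_2)|\lesssim|\nabla\Phi|+(\kappa\kappa')^{1/2}|\nabla X_1\times\nabla X_2| .
\]
For the first term we apply the coarea formula to $\Phi$, whose level sets have area $O(\kappa^2)$. For the second we apply it to $(X_1,X_2)$, whose fibres have length $O(\kappa)$. Uniformly in $\lambda'$,
\[
\iint_{X_1^2+X_2^2\lesssim\kappa'}\frac{T\,dX_1dX_2}{\jb{T(\lambda'\pm X_1^2\pm X_2^2)}}\lesssim\log^2(T\jb{\kappa'}).
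\]
This proves \eqref{eq:dyadic}.
\end{proof}

Let $\mathcal O$ be the union of the optic axes and $\mathcal C$ the union of the cones $\R H_i$. We measure the degeneracy of an interaction by the continuous function
\[
\mathfrak b=\min\{\operatorname{dist}(\xi_1,\mathcal O\cup\mathcal C),\ \operatorname{dist}(\xi_2,\mathcal O),\ |\xi_1\cdot(v_1-v_2)|\}.
\]

\begin{lemma}\label{lem:bad}
There is $L\geq1$ such that, for small $\delta_0$ and $\delta=\delta_0^L$, the integral of $J_\lambda$ over $\Omega(\delta_0)\cap\{|\Phi|\le\delta,\ \mathfrak b\le\delta\}$ is $O(\delta_0\log^2T)$.
\end{lemma}

\begin{proof}
If $d=\Phi=0$, then $\sigma_1=\sigma_2=\sigma_3$. All $r_l$ then lie in one eigenspace, so $\mathfrak m=0$ by \eqref{eq:null}. By compactness and (F2), there is $L_1$ such that $d,|\Phi|\le\delta_0^{L_1}$ implies $|\mathfrak m|\le\delta_0|\xi_3|$. In Case 2 of the previous proof, \eqref{eq:second} also gives $|\mathfrak m|\le\delta_0\kappa'd$ if $L_1$ is large. So that proof gains a factor $\delta_0$ on $\{d\le\delta_0^{L_1}\}$.

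Next, $v_1=v_2$ and $\Phi=0$ imply $d=0$. Otherwise $v_1=v_2=\bar v_i$ for some $i$, and $\omega_3=\bar v_i\cdot\xi_3$. By \eqref{eq:rho}, the $\sigma_l$ would be three distinct collinear points of the ellipse $H_i$, which is impossible. By (F2), there is $L_2$ such that $|\nabla\Phi|\ge\delta_0^{L_2}$ whenever $d\ge\delta_0^{L_1}$ and $|\Phi|\le\delta_0^{L_2}$.

By the coarea formula and Lemma \ref{lem:area}, it now suffices to show that level sets of $\Phi$ have dimension at most two, and meet $\{\mathfrak b=0\}$ in dimension at most one. A level set contains no radial segment $\{s\xi_1\}$ with $\xi_1\notin\R\xi_3$. Indeed, $\omega_2$ would be affine along it, so $\sigma_2$ would trace a line segment in $\cS$. This gives the first claim.

It also excludes two-dimensional pieces of $\mathcal C$, and two-dimensional pieces on which $\xi_1\cdot\nabla\Phi=0$ and $\nabla\Phi\neq0$, since both are ruled by radial segments. Finally, $\nabla\Phi=0$ forces $\xi_1\in\mathcal C\cup\R\xi_3$.
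\end{proof}

\subsection{Quadratic terms}
Consider the contribution to $\cF G_2(\lambda_3,\xi_3)$ of two waves $f_{R_1,\lambda_1}$ and $f_{R_2,\lambda_2}$ with $R_1\le R_2$. There are $O(\log^2T)$ pairs $(R_1,R_2)$. Integration in time produces the kernel
\[
\mathfrak m\;T\hat\chi_1(-T(\Phi+\lambda_3-\lambda_1-\lambda_2)).
\]
Integrating its absolute value against $\jb{\lambda_l}^{-1}d|\nu_{R_l}|$, $l=1,2$, gives at most a constant times $|\mathfrak m|\,T\jb{T(\Phi+\lambda_3)}^{-1}\log T$.

Set $\delta_0=T^{-4k}$ and $\delta=\delta_0^L$. For small $k$, all $|\lambda_l|$ are $\lesssim T^{-a}/\delta_0\ll\delta$ on $\Omega(\delta_0/2)$. So the region $|\Phi|>\delta$ is negligible there. Choose a smooth cutoff $\Theta(\xi_1,\xi_2)\in[0,1]$ that equals $1$ on $\Omega(\delta_0)\cap\{\mathfrak b\ge\delta\}$, is supported in $\Omega(\delta_0/2)\cap\{\mathfrak b\ge\delta/2\}$, and satisfies $|\partial^\beta\Theta|\lesssim\delta^{-C|\beta|}$.

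By \eqref{eq:f} and Lemmas \ref{lem:Schur} and \ref{lem:bad}, the part with $1-\Theta$ contributes $O(\epsilon^2T^{-2k}\log^3T)$ to $\|G_2\|_T$. For the part with $\Theta$ we take a small constant $\theta>0$, specified in (iii), and set
\[
p=\frac{100}{\theta k},\qquad\eta=\frac{\theta k}{800}.
\]
Then $k_1\ge k(1-\theta/5)$. We distinguish three cases.

(i) \emph{$R_2\le T^{1-\theta/400}$.} Both waves are free, and $|\partial^\beta\hat f_{R_l,0}|\lesssim\epsilon R_l^{5+|\beta|}$. Moreover $|\nabla\Phi|\gtrsim\delta^2$ on the support of $\Theta$. Each integration by parts in $\xi_1$ gains $\delta^{-C}T^{-\theta/400}$. For small $k$, the contribution is $O(\epsilon^2T^{-1})$.

(ii) \emph{$R_2>T^{1-\theta/400}$ and $R_1\ge T^\theta$.} Lemma \ref{lem:Schur} and \eqref{eq:f} give the bound
\[
\epsilon^2(R_1R_2)^{-k_1}\log^3T\le\epsilon^2T^{-k(1+\theta/2)}\log^3T .
\]

(iii) \emph{$R_2>T^{1-\theta/400}$ and $R_1<T^\theta$.} Fix $\lambda_2,\lambda_3$. Consider the linear operator that sends $|\xi_2|\jb{\xi_2}^{10}\hat f_{R_2,\lambda_2}$ to the contribution to $|\xi_3|\cF G_2$. By Lemma \ref{lem:Schur}, its norm on $L^\infty$ is $O(\epsilon\log^2T)$. We claim that its norm on $L^2$ is
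\begin{equation}\label{eq:L2}
\lesssim\epsilon\,T^{-1/2}(R_1/\delta)^C .
\end{equation}

We choose $\theta$ small, and then $k$ small, so that \eqref{eq:L2} is $O(\epsilon T^{-1/4})$. By interpolation, the norm on $L^p$ is $O(\epsilon T^{-1/(2p)}\log^2T)$. Hence the contribution is at most
\[
\epsilon^2T^{-\theta k/200}R_2^{-k+\eta}\log^3T\le\epsilon^2T^{-k-\theta k/800}\log^3T .
\]

It remains to prove \eqref{eq:L2}. Let $\Psi(\xi_3,\xi_2)=\omega_1(\xi_3-\xi_2)+\omega_2(\xi_2)$. Before the integration in time, and up to a unimodular factor and a multiplier of size $\delta^{-C}$, the operator has the form
\[
\mathcal Tf(t,\xi_3)=\chi_1(t/T)\int e^{-it\Psi}\mathfrak a(\xi_3,\xi_2)f(\xi_2)\,d\xi_2 .
\]
The amplitude $\mathfrak a$ contains $\Theta$ and $\hat f_{R_1,0}$, and its $C^4$ norm is $O(\epsilon(R_1/\delta)^C)$.

The differential of $\xi_2\mapsto(\Psi,\nabla_{\xi_3}\Psi)$ is $e\mapsto((v_2-v_1)\cdot e,-\nabla^2\omega_1e)$. It is injective where $\mathfrak b>0$, because the kernel of $\nabla^2\omega_1$ is $\R\xi_1$. By (F2), it is bounded below by $\delta^C$ on the support of $\Theta$.

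We cut $\xi_2$-space into balls whose radius is a large power of $\delta$. For $\xi_2,\xi_2'$ in one ball, the phase of the kernel of $\mathcal T^*\mathcal T$ has gradient $\gtrsim\delta^CT|\xi_2-\xi_2'|$ in $(t/T,\xi_3)$. Its higher derivatives are $O(\delta^{-C}T|\xi_2-\xi_2'|)$. Four integrations by parts bound the kernel by
\[
\epsilon^2(R_1/\delta)^C\,T\jb{T(\xi_2-\xi_2')}^{-4}.
\]
Schur's test gives $\|\mathcal T\|_{L^2\to L^2_{t,\xi_3}}\lesssim\epsilon T^{-1}(R_1/\delta)^C$. The Cauchy--Schwarz inequality in $t$ yields \eqref{eq:L2}.

All cases gain a power of $T$ beyond $T^{-k}$, which absorbs the logarithms. This proves Proposition \ref{prop:radiation}.
\hfill$\Box$

\section{Pointwise estimates}\label{sec:pointwise}

We prove Proposition \ref{prop:pointwise}. For bounded times it follows from the local theory. Otherwise we use \eqref{eq:decomp} with $|\alpha|\le n$, $|x|\lesssim t$, and $\epsilon_1\lesssim\epsilon_0$.

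\subsection{The resonant part}
By Proposition \ref{prop:linear}(b) and \eqref{eq:f}, the terms with $R\le T/4$ are bounded by
\[
\epsilon_0W\sum_RR^{-k_1}\log(2+R)\lesssim\epsilon_0W .
\]
For $R\sim T$ we write $(\lambda,\xi)=s(\lambda',z)$ with $z\in\mathbb S^2$, localize to $s\sim\kappa$, and integrate by parts twice in $s$. By \eqref{eq:f}, the result is at most
\begin{multline*}
\epsilon_0T^{-k_1}\kappa^3\jb{\kappa}^{-20}\iint R\jb{\kappa R\lambda'}^{-1}\jb{\kappa(x\cdot z-t\omega_j-t\lambda')}^{-2}d\lambda'dz\\
\lesssim\epsilon_0T^{-k_1}\kappa^2\jb{\kappa}^{-20}\int\jb{\kappa(x\cdot z-t\omega_j)}^{-1}dz .
\end{multline*}
By Proposition \ref{prop:linear}(a), the sum over $\kappa$ is $O(\epsilon_0W)$. In both arguments, applying $\Gamma_i$ replaces $W$ by $W_i$.

\subsection{The non-resonant part}
Put $\Lambda=T^{C_1a}$, and let $a$ be small. By \eqref{eq:w} we have $|w|\lesssim\epsilon^2W$. We also have $|\Gamma_iw|\lesssim\epsilon^2W_i$ unless $|y_i|\le\Lambda$. So we fix a point $(s_0,y_0)$ with $|y_0|\le\Lambda$ in the moving coordinates of Section \ref{sec:energy}, and drop $i$. We must show that $|\Gamma w(s_0,y_0)|\lesssim\epsilon^2/T$, and here no loss is permitted.

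Let $P$ be a smooth Littlewood--Paley projection to $\Lambda^{-1}\lesssim|\xi|\lesssim\Lambda$. By \eqref{eq:w}, $|(1-P)w|\lesssim\epsilon^2/T$. Let $G=Z^\alpha Q_R$ with $R\sim T$. Define $G_1(y)\in\operatorname{ran}\Gamma$ by requiring $\Gamma G_1$ to be the projection of $G(s_0,y)$ to $\operatorname{ran}\Gamma$.

Within distance $T^{1/2}$ of $(s_0,y_0)$, the identity $t\partial_s=S-y\cdot\nabla$ gives $|\partial_sG|\lesssim\epsilon^2T^{-2+2\eta}$. In the same region, the projection of $G$ to $\ker\Gamma$ is $O(\epsilon^2T^{-3/2+3\eta})$ by \eqref{eq:nullK}. Everywhere we have $|G|\lesssim\epsilon^2/T$, because $\cP(n,0)\lesssim\epsilon$. Together these bounds give
\[
|G(s,y)-\Gamma G_1(y)|\lesssim\epsilon^2T^{-3/2+3\eta}\jb{(s-s_0,y-y_0)} .
\]
By the symbol bounds and Plancherel's theorem, the kernel of $M_R(D)P$ has weighted $L^1$ norm $O(T^{Ca})$ for the weight $\jb{(s,y)}$. For small $a$ we may therefore replace $G$ by the stationary source $\Gamma G_1$. This amounts to setting $\tau'=0$, that is, $\tau+\omega_j=\omega_j\rho_j^2$.

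On the Fourier support of $P$, formula \eqref{eq:M} now gives
\[
\Gamma M_R\Gamma=-\sum_j(1-\psi_j)E_j+O(T^{-10}),\qquad E_j=\frac{\Gamma\Pi_j\Gamma}{\rho_j^2},\quad\psi_j=\psi\Big(\frac{R^a\omega_j\rho_j^2}{|\xi|}\Big).
\]
By Lemma \ref{lem:geometry}(c), the vectors $\Gamma r_j/\rho_j$ form an orthonormal basis of $\operatorname{ran}\Gamma$ for almost every $\xi$. So $\sum_jE_j$ is the identity on $\operatorname{ran}\Gamma$. The main term is therefore $-PG_1$, which is $O(\epsilon^2/T)$.

It remains to bound $\psi_jE_jPG_1$. The symbol $\psi_jE_j$ is homogeneous of degree zero, and it is supported within an angle $\rho\sim T^{-a/2}$ of the cone $\R H_i$. There $E_j$ is smooth, since $\Gamma r_j/X$ is smooth and non-zero. At unit frequency the symbol is a sum of $O(\rho^{-1/2})$ bump functions adapted to boxes of size $1\times\rho^{1/2}\times\rho$.

Its kernel is thus $O(\rho^{-1/2})$ in $L^1$ and $O(\rho^{1/2})$ in $L^2$, and hence $O(\rho^{1/6})$ in $L^{3/2}$. At frequency $\kappa$, the last bound becomes $\kappa\rho^{1/6}$. The part of $G_1$ at frequency $\kappa$ has $L^3$ norm $O(\jb{\kappa}^{-2}\epsilon^2T^{-1+2\eta}\log T)$. Since $\eta\ll a$, H\"older's inequality yields
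\[
\|\psi_jE_jPG_1\|_\infty\lesssim\epsilon^2T^{-1+2\eta-a/12}\log T\lesssim\epsilon^2/T .
\]
As $\epsilon^2\le\epsilon_0$, Proposition \ref{prop:pointwise} follows.
\hfill$\Box$

\subsection{Conclusion of the proof of Theorem \ref{thm:global}}\label{subsec:conclusion}
The constants have been chosen in the order $a$, $\theta$, $k$, $(p,\eta)$, $n$, $\epsilon_*$. Global existence and \eqref{eq:decay} are now established.

The free waves $f_{R,0}$ with $R\le T/4$ do not depend on $T$, nor on $\ell\ge2R$. For the empty word $\alpha$, set $u_+=e^{-tA(\partial)}\sum_Rf_{R,0}$. Apply \eqref{eq:decomp}, \eqref{eq:f}, and \eqref{eq:w} to the derivatives of order at most $s$. This shows that the sum converges in $H^s$, and that for $t\sim T$
\[
\|u(t)-u_+(t)\|_{H^s}\lesssim\epsilon_0T^{-k_1}\log T+\epsilon^2T^{C_1a}\|W^2\|_{L^2_x}.
\]
Since $\|W^2\|_{L^2_x}\lesssim T^{-1/2}$, the theorem follows.
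\hfill$\Box$

\section{Necessity of the null condition}\label{sec:necessity}

We prove Theorem \ref{thm:necessary} by testing against free waves, an idea due to Glassey \cite{Gl}. Let $\cS_0$ be $\cS$ without the conical points and the $H_i$. For $\sigma\in\cS_0$, let $\pm r(\sigma)$ be the unit polarization.

\begin{lemma}\label{lem:ae}
If \eqref{eq:null} fails, then $h_3(r(\sigma))\ne0$ for almost every $\sigma\in\cS_0$.
\end{lemma}

\begin{proof}
Without the conical points, $\cS$ consists of two connected analytic sheets, and $h_3(r)^2$ is analytic on them. If it vanishes on a set of positive measure, it vanishes on one sheet. By Lemma \ref{lem:geometry}(a), along lines crossing an optic axis the eigenvalues and eigenvectors continue analytically from one sheet to the other. So it vanishes on both sheets. Every unit vector of a double eigenspace is a limit of simple eigenvectors, again by Lemma \ref{lem:geometry}(a). Hence \eqref{eq:null} holds.
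\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Consider real free waves of the form
\[
g(t,x)=\int_{\cS_0}\int_\R e^{i\kappa(x\cdot\sigma-t)}\mathfrak a(\kappa,\sigma)\,d\kappa\,d\sigma,
\]
where $\mathfrak a\in C_c^\infty((\R\setminus0)\times\cS_0)$ is parallel to $r(\sigma)$. They are dense among the free waves of finite energy. By Lemma \ref{lem:geometry}, $v$ embeds $\cS_0$ into the ray surface, and $\cS_0$ has non-zero Gaussian curvature. For $|q|\ll t$, stationary phase in $\sigma$ gives
\[
g(t,(t+q)v(\sigma))=t^{-1}G(q,\sigma)+O(t^{-2}\jb{q}^{-\infty}),
\]
and $g$ decays rapidly elsewhere. The Fourier transform of $G$ in $q$ is $\mathfrak a$ times a smooth non-vanishing function.

In these coordinates $dx=(t+q)^2dq\,d\varsigma(\sigma)$, with a smooth positive measure $\varsigma$. Hence $g\mapsto G$ is an isometry into $L^2(dq\,d\varsigma)$, and it extends to all free waves of finite energy. Let $F$ be the image of $u_+$. Then
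\begin{equation}\label{eq:limit}
\lim_{t\to\infty}t\int h_3(u_+,u_+,\partial_tg)\,dx=-\iint h_3(F,F,\partial_qG)\,dq\,d\varsigma=:-I .
\end{equation}
This is immediate if $u_+$ has the same form as $g$. It extends to all $u_+$ by density, because $\|\partial_tg\|_\infty\lesssim1/t$.

By density and Sobolev embedding, $\|u_+(t)\|_\infty\to0$, and therefore $\|u(t)\|_\infty\to0$. The equation and \eqref{eq:limit} yield
\[
\frac{d}{dt}\jb{u,g}=-\jb{\nabla h(u)-u,\partial_tg}=\frac{3I+o(1)}{t}.
\]
Since $\jb{u,g}$ is bounded, $I=0$ for every $g$.

It follows that, for almost every $\sigma$, the integrable function $q\mapsto h_3(r(\sigma))|F(q,\sigma)|^2$ has a Fourier transform that vanishes outside the origin. So this function is zero. By Lemma \ref{lem:ae}, $F=0$, and hence $u_+=0$. The conserved energy $\int h(u)\,dx\sim\|u\|_{L^2}^2$ then vanishes, and $u=0$.
\end{proof}

\end{document}
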